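\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{remark}{Remark}[section]}
\newtheorem{proposition}[remark]{Proposition}
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{theorem}[remark]{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\actson}{\curvearrowright}
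\newcommand{\wt}{\widetilde}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{center}
{\LARGE\bf Every ergodic nonsingular transformation is\\[0.7ex] orbit equivalent to a diffeomorphism}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We solve the smooth realization problem for amenable ergodic equivalence relations. Every ergodic nonsingular transformation of a nonatomic space is orbit equivalent to a real analytic diffeomorphism of $\T^3$, to a $C^\infty$ diffeomorphism of $\T^2$ and to a $C^\infty$ diffeomorphism of any closed connected manifold of dimension at least three, always with respect to the Lebesgue measure class. In particular, these diffeomorphisms realize all ergodic flows as associated flows, and all injective factors of type II or III as crossed products.
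\end{abstract}

\section{Introduction and main results}

A diffeomorphism of a closed manifold preserves the Lebesgue measure class, so that it can be viewed as a nonsingular transformation. Ergodic nonsingular transformations were classified up to orbit equivalence by Dye and Krieger \cite{Dye59,Kri76}. There is one class of type II$_1$ and one of type II$_\infty$. In type III, the \emph{associated flow} is a complete invariant, and it can be any conservative ergodic action of $\R$. The smooth realization problem asks which of these classes contain a diffeomorphism. Equivalently, one asks which injective factors are the crossed product of a diffeomorphism. This problem is the subject of \cite{Haw90}. In the survey \cite{DS08}, it appears as the question which ergodic flows are associated with smooth systems of type III$_0$.

On the circle, the answer was found by Katznelson \cite{Kat79}, see also \cite{HW84}: the ergodic $C^\infty$ diffeomorphisms of $\T$ realize precisely the classes of product type, which correspond to the ITPFI factors. By \cite{CW85}, their associated flows are approximately transitive. This is a strong restriction, which excludes for instance all probability measure preserving flows of positive entropy. In higher dimensions, Hawkins found diffeomorphisms that are not of product type \cite{Haw82} and realized each type III$_\lambda$ on each connected manifold of dimension at least three \cite{Haw83}. The most general result so far is her theorem \cite{Haw90} that a free ergodic $C^\infty$ flow on a connected manifold is the associated flow of a $C^\infty$ diffeomorphism of another manifold, of larger dimension.

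That theorem starts from a smooth model of the flow. On a closed manifold, such a model need not exist, as any flow of infinite entropy shows. Up to conjugacy, there are obstructions to smooth volume preserving models even for transformations of entropy zero, see \cite{OAI26}. We prove that up to orbit equivalence, no obstruction remains.

\begin{letterthm}\label{thm.main}
Let $S$ be an ergodic nonsingular transformation of a nonatomic standard probability space.
\begin{enumerate}
\item $S$ is orbit equivalent to a real analytic diffeomorphism of $\T^3$.
\item For every $d \geq 2$, $S$ is orbit equivalent to a $C^\infty$ diffeomorphism of $\T^d$ that is topologically conjugate to a minimal translation.
\item For every closed connected manifold $N$ with $\dim N \geq 3$, $S$ is orbit equivalent to a $C^\infty$ diffeomorphism of $N$.
\end{enumerate}
In each of the three cases, every ergodic flow arises as the associated flow.
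\end{letterthm}

By Katznelson's theorem, dimension two is the smallest possible. Our methods do not cover closed surfaces other than the torus, nor real analytic diffeomorphisms of $\T^2$.

Together with the classification of injective factors, Theorem \ref{thm.main} also determines which injective factors come from smooth foliations, in the sense of \cite{Con82}.

\begin{lettercor}\label{cor.factors}
Every injective factor of type II or III with separable predual is isomorphic with $L^\infty(\T^2) \rtimes_f \Z$ for a $C^\infty$ diffeomorphism $f$. If the factor is infinite, it is the von Neumann algebra of a $C^\infty$ foliation of $\T^3$ by curves that is homeomorphic to a linear foliation.
\end{lettercor}

For point 1 of Theorem \ref{thm.main}, one ingredient is the skew product construction of Vaes and Verjans \cite[Section 3]{VV22}. They attach to an ergodic flow $\R \actson^\al Y$ a pair of commuting measure scaling flows, and they let the Radon-Nikodym cocycle of a type III$_1$ action drive one of the two. The Maharam extension of the type III$_1$ action is ergodic, so that this action leaves no trace in the associated flow. In their main examples, a subgroup of $\SL(n,\R)$ acts on $(\R^n \times Y)/\R$, where $\R$ acts on $\R^n$ by dilations. All ingredients are analytic, except for $Y$.

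We use their idea twice. First, driving \emph{both} scaling flows turns $\al$ into a cocycle over a measure preserving amenable equivalence relation. Unlike the flow itself, this cocycle can always be made analytic. Second, we let the analytic cocycle drive the dilations of a vector space, which extend to projective space. This leads to the following explicit form of Theorem \ref{thm.main}.1, and to analytic counterparts of the actions in \cite{VV22}.

\begin{letterthm}\label{thm.analytic}
For every ergodic flow $\R \actson^\al (Y,\eta)$, there exist a minimal translation $x \mapsto x+\theta$ of $\T^2$ and real analytic functions $b,c : \T^2 \to \R$ with the following properties.
\begin{enumerate}
\item The cocycle generated by $c$ has Mackey range $\al$.
\item The diffeomorphism
\begin{equation}\label{eq.skew}
\T^2 \times \RP^1 \to \T^2 \times \RP^1 : (x,y) \mapsto \bigl(x+\theta \, , \, e^{c(x)} y + b(x)\bigr)
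\end{equation}
is ergodic, with associated flow $\al$.
\item Let $n \geq 3$ and let $M$ be the closed analytic manifold obtained by dividing the space $\RP^n \times (\R^n \setminus \{0\}) \times \T^2$ by the transformation
\begin{equation}\label{eq.deck}
\Delta(v,w,x) = \bigl(2 e^{c(x)/n} v \, , \, w/2 \, , \, x+\theta\bigr) \; , \quad\text{where $v \in \R^n \subset \RP^n$.}
\end{equation}
If $\Gamma < \SL(n,\R)$ is a lattice or a countable dense subgroup, the analytic action $\Gamma \actson M$ given by $g \cdot (v,w,x) = (gv,gw,x)$ is essentially free and ergodic, with associated flow $\al$.
\end{enumerate}
\end{letterthm}

To smoothen a cocycle, or a measure, we first write it in terms of interactions between consecutive blocks of a binary sequence. We then store these blocks far apart in the binary expansion of a point of the torus, with consecutive blocks in different coordinates. Every interaction is then invariant under a rational translation that approximates $\theta$ as well as we like. So the approximation by conjugation method of Anosov and Katok \cite{AK70} applies. This is the step that needs two coordinates. Translations of $\T^2$ with such alternating denominators were used before by Yoccoz \cite{Yoc95} and Fayad \cite{Fay02}. Conjugating a linear map by a singular homeomorphism is the method of \cite{Kat79}. In \cite{Kos14}, it was combined with Markov measures to produce $C^1$ Anosov diffeomorphisms of type III$_1$.

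We prove Theorem \ref{thm.analytic} and point 1 of Theorem \ref{thm.main} in Section \ref{sec.analytic}. Point 2 and Corollary \ref{cor.factors} are proven in Section \ref{sec.torus}, and point 3 in Section \ref{sec.manifolds}.

\section{Preliminaries}\label{sec.prelim}

All measure spaces are standard and all transformations are invertible. Let $\cR$ be a countable nonsingular equivalence relation on $(X,\mu)$ and let $L$ be a locally compact second countable group. A \emph{cocycle} is a Borel map $\ka : \cR \to L$ satisfying $\ka(x,x')\ka(x',x'') = \ka(x,x'')$ a.e. We put
$$\cA(\ka) = \{F \in L^\infty(X \times L) \mid F(x,\ka(x,x')g) = F(x',g) \;\text{for a.e.\ $(x,x') \in \cR$, $g \in L$}\} \; .$$
The group $L$ acts on $\cA(\ka)$ by right translation in the second variable. The point realization of this action is the \emph{Mackey range} of $\ka$. It is ergodic if and only if $\cR$ is ergodic. It does not change if we replace $\ka$ by a cohomologous cocycle, or if we restrict $\cR$ to a Borel set that meets a.e.\ class. When $T$ is a free nonsingular transformation, a Borel map $A : X \to L$ generates the cocycle with $\ka(Tx,x) = A(x)$.

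We denote by $\om_\mu : \cR \to \R$ the logarithm of the Radon-Nikodym cocycle, with the convention that $\om_\mu(f(x),x)$ is the logarithm of the Jacobian of $f$ at $x$ when $f$ is a diffeomorphism. The skew product by $\om_\mu$ on $X \times \R$ is the \emph{Maharam extension}, and the Mackey range of $\om_\mu$ is the \emph{associated flow}. An ergodic relation on a nonatomic space has type II$_1$, resp.\ II$_\infty$, if it admits a finite, resp.\ an infinite $\sigma$-finite, invariant measure equivalent with $\mu$. Such a measure is unique up to a scalar, and it exists if and only if the associated flow is the translation flow $\R \actson \R$. Otherwise, the type is III.

\begin{theorem}[{\cite{Dye59,Kri76}, see also \cite{HO81}}]\label{thm.krieger}
Two ergodic nonsingular transformations of nonatomic spaces are orbit equivalent if and only if they have the same type and isomorphic associated flows.
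\end{theorem}

We write $\Om = \{0,1\}^\N$, with uniform product measure $\lambda$. The \emph{tail relation} $\cT$ consists of the pairs of sequences that differ in finitely many places. By \cite{Dye59,CFW81}, every amenable ergodic relation of type II$_1$ is isomorphic with $(\cT,\lambda)$.

For every $S$ as in Theorem \ref{thm.main}, there is an ergodic $\cT$-quasi-invariant probability measure $\mu$ on $\Om$ such that $(\cT,\mu)$ has the same type and associated flow as $S$. In type II$_1$, we take $\mu = \lambda$. In the other cases, we use \cite[Theorem 7.1]{DJK94}, by which the orbit relation of $S$ is Borel isomorphic with the restriction of $\cT$ to a Borel set. We transport the measure to this set, and let $\mu$ be a convex combination, with positive weights, of its translates under $\bigoplus_\N \Z/2\Z$.

Throughout the paper, $G$ is the group of affine maps $y \mapsto e^c y + b$ of the real line and $\chi : G \to \R$ is the homomorphism that sends this map to $c$. We say that a $G$-valued cocycle has Mackey range $\al \circ \chi$ if every $g \in G$ acts on the Mackey range as $\al_{\chi(g)}$. The next lemma expresses that the Maharam extension of $G \actson \R$ is the translation action $G \actson G$.

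\begin{lemma}\label{lem.affine}
Assume that $\cR$ preserves $\mu$ and that $\ka : \cR \to G$ has Mackey range $\al \circ \chi$ for an ergodic flow $\al$. Then $\chi \circ \ka$ has Mackey range $\al$. Moreover, the relation $(x',y) \sim (x,\ka(x,x')(y))$ on $X \times \R$ is ergodic, with associated flow $\al$.
\end{lemma}
\begin{proof}
The kernel of $\chi$ acts trivially on $\cA(\ka)$. So the functions in $\cA(\ka)$ only depend on $(x,\chi(g))$, which means that $\cA(\ka) = \cA(\chi \circ \ka)$.

For the relation on $X \times \R$, the logarithm of the Radon-Nikodym cocycle is $\chi \circ \ka$. The map $(x,g) \mapsto (x,g(0),\chi(g))$ thus identifies the skew product by $\ka$ on $X \times G$ with the Maharam extension of this relation. It turns right multiplication by the dilation $y \mapsto e^t y$ into translation by $t$ in the last variable. So the associated flow is $\al$. Since $\al$ is ergodic, so is the relation.
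\end{proof}

\section{Skew products and cocycles with prescribed Mackey range}

Denote by $\Lambda < G$ the countable dense subgroup of maps $y \mapsto qy+b$ with $q,b \in \Q$ and $q > 0$. It is known that every amenable ergodic action is a Mackey range over a measure preserving transformation, see \cite{GS90,AEG94}. The version that we need follows directly from the construction in \cite[Propositions 3.1 and 3.4]{VV22}, applied to two copies of the type III$_1$ action $\Lambda \actson \R$.

\begin{proposition}\label{prop.measurable}
For every ergodic flow $\R \actson^\al (Y,\eta)$, there is a cocycle $\ka : \cT \to \Lambda$ over $(\Om,\lambda)$ that has Mackey range $\al \circ \chi$ when viewed as a $G$-valued cocycle.
\end{proposition}
\begin{proof}
Let $\om_\al$ be the logarithm of the Radon-Nikodym cocycle of $\al$. Following \cite{VV22}, we equip $Z = Y \times \R$ with the measure $\zeta = \eta \times e^{-s} ds$ and with the action
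$$\R^2 \actson Z : (t,r) \cdot (y,s) = (\al_t(y), \om_\al(t,y) + t + r + s) \; .$$
Then $\zeta((t,r) \cdot E) = e^{-t-r} \zeta(E)$ for all Borel sets $E$. Denote by $p : Z \to Y$ the projection.

Let $\Lambda \actson B = [0,1]^\Lambda$ be the Bernoulli action. Define the solvable group
$$\Sigma = \{(g_0,g_1,g_2) \in \Lambda^3 \mid \chi(g_0) + \chi(g_1) = 0\}$$
and let it act on $X = B \times \R \times \R \times Z$ by
$$(g_0,g_1,g_2) \cdot (w,y_1,y_2,z) = \bigl(g_0 \cdot w \, , \, g_1(y_1) \, , \, g_2(y_2) \, , \, (\chi(g_1),\chi(g_2)) \cdot z\bigr) \; .$$
This action is essentially free and preserves the product measure. The homomorphism $(g_0,g_1,g_2) \mapsto g_0$ defines a cocycle $\ka$ on its orbit relation. We compute $\cA(\ka) \subset L^\infty(X \times G)$.

Take $F \in \cA(\ka)$. The group $\Sigma$ contains the rational translations $\tau_b : y \mapsto y+b$ in each of its three coordinates. Invariance under the last two copies of $\Q$ implies that $F$ does not depend on $y_1,y_2$. Invariance under the first copy says that
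$$F(\tau_b \cdot w,z,g) = F(w,z,\tau_{-b} \, g) \quad\text{for all $b \in \Q$.}$$
Take $b = 1/k$ and let $k \to \infty$. The right hand side tends weak$^*$ to $F$. Since the Bernoulli action is mixing, the left hand side tends weak$^*$ to the integral of $F$ over the variable $w$. So $F$ does not depend on $w$. The same equality then shows that $F$ is a function of $z$ and $s = \chi(g)$.

The remaining condition is that $F((-t,r) \cdot z, s+t) = F(z,s)$ for all $t,r \in \chi(\Lambda)$ and hence, by continuity, for all $t,r \in \R$. This holds if and only if $F(z,s) = F_0(\al_s(p(z)))$ for some $F_0 \in L^\infty(Y)$. So the Mackey range of $\ka$ is $\al \circ \chi$. In particular, $\Sigma \actson X$ is ergodic. The restriction of its orbit relation to a set of finite positive measure is amenable and of type II$_1$, and thus isomorphic with $(\cT,\lambda)$.
\end{proof}

\section{From the tail relation to translations of a torus}\label{sec.transfer}

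A \emph{block decomposition} is a sequence of integers $0 = n_0 < n_1 < n_2 < \cdots$. We write $\ell_k = n_k - n_{k-1}$. For $a \in \Om$, we denote by $a_k \in \{0,1\}^{\ell_k}$ the block of digits in the positions $n_{k-1}+1,\ldots,n_k$.

When the blocks are long enough, only consecutive blocks interact. Point 2 of the following lemma is a version of the theorem of Dooley and Hamachi \cite{DH03} on Markov odometers. We include a proof, because we need this precise form.

\begin{lemma}\label{lem.blocks}
\begin{enumerate}
\item Let $\ka : \cT \to \Lambda$ be a cocycle over $(\Om,\lambda)$. There exist a block decomposition and maps $u_k : \{0,1\}^{\ell_k} \times \{0,1\}^{\ell_{k+1}} \to \Lambda$ such that $\ka$ is cohomologous with
\begin{equation}\label{eq.nearest}
\ka_0(a,a') = \lim_n U_n(a) \, U_n(a')^{-1} \; , \quad\text{where}\quad U_n(a) = u_1(a_1,a_2) \cdots u_n(a_n,a_{n+1}) \; .
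\end{equation}
\item Let $\mu$ be a $\cT$-quasi-invariant probability measure. There exist a block decomposition and a measure $\mu' \sim \mu$ under which $(a_k)_{k \geq 1}$ is a Markov chain with strictly positive transition probabilities and with $a_1$ uniformly distributed.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Denote by $a^{(k)}$ the sequence $a$ with its first $k$ blocks replaced by zeros. The function $v_k(a) = \ka(a^{(k-1)},a^{(k)})$ takes countably many values and does not depend on the first $n_{k-1}$ digits. Start with $n_1 = 1$. Once $n_k$ is given, we can choose $n_{k+1}$ and $u_k$ such that $v_k(a) = u_k(a_k,a_{k+1})$ outside a set of measure $2^{-k}$.

Put $V_n(a) = v_1(a) \cdots v_n(a) = \ka(a,a^{(n)})$. By the Borel-Cantelli lemma, for a.e.\ $a$, the sequence $V_n(a) U_n(a)^{-1}$ is eventually constant, with value $\vphi(a)$. When $(a,a') \in \cT$ and $n$ is large, we have $\ka(a,a') = V_n(a) V_n(a')^{-1}$. So the sequence in \eqref{eq.nearest} is eventually constant and $\ka(a,a') = \vphi(a) \ka_0(a,a') \vphi(a')^{-1}$.

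2. By quasi-invariance, all cylinder sets have positive measure. Once $n_k$ is given, the conditional law of $a_k$ given the digits in positions $n_k+1,\ldots,j$ converges in $L^1$ as $j \to \infty$, by the martingale theorem. We can thus choose $n_{k+1}$ such that, whatever the later choices,
\begin{equation}\label{eq.martingale}
\int_\Om \bigl\| \mu(a_k = \cdot \mid a_{k+1},\ldots,a_n) - \mu(a_k = \cdot \mid a_{k+1}) \bigr\|_1 \, d\mu \leq 2^{-k} \quad\text{for all $n > k$.}
\end{equation}
Let $\mu'$ be the Markov measure that gives each pair $(a_k,a_{k+1})$ the same law as $\mu$. Then
$$\mu'(a_k,\ldots,a_n) = \mu(a_k \mid a_{k+1}) \, \mu'(a_{k+1},\ldots,a_n) \; .$$
Let $\delta_{k,n}$ be the $\ell^1$-distance between the laws of $(a_k,\ldots,a_n)$ under $\mu$ and $\mu'$. We have $\delta_{n,n} = 0$, and \eqref{eq.martingale} gives $\delta_{k,n} \leq 2^{-k} + \delta_{k+1,n}$. Hence, $\delta_{k,n} \leq 2^{1-k}$ for all $n \geq k$. A $\cT$-invariant Borel set only depends on $(a_j)_{j \geq k}$, for every $k$. So $\mu$ and $\mu'$ agree on such sets. Both measures are quasi-invariant, so that a Borel set is negligible if and only if its saturation is. Therefore, $\mu \sim \mu'$. Making $a_1$ uniformly distributed does not change the measure class.
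\end{proof}

Fix a block decomposition and an integer $d \geq 2$. Write $\T = \R/\Z$ and let $e_1,\ldots,e_d$ be the standard basis of $\R^d$. We use the maximum norm, and $R_\gamma$ denotes the translation of $\T^d$ by $\gamma$. Define $i(k) \in \{1,\ldots,d\}$ by $i(k) \equiv k \bmod d$. We call a sequence of positive integers $(s_k)_{k \geq 1}$ \emph{admissible} if
\begin{equation}\label{eq.admissible}
s_k \geq 2 s_{k-1} + \ell_{k-1} + k \quad\text{for all $k \geq 2$.}
\end{equation}
Given such a sequence, we put
$$z_k : \T^d \to \T : z_k(x) = 2^{s_k} x_{i(k)} \; , \qquad \theta_n = \sum_{k=1}^n 2^{-s_k} e_{i(k)} \; , \qquad \theta = \lim_n \theta_n \; .$$
Because $i(n) \neq i(n+1)$, we have
\begin{equation}\label{eq.key}
z_n(\theta_{n+1}) = z_{n+1}(\theta_{n+1}) = 0 \quad\text{for all $n \geq 1$.}
\end{equation}
Define $\pi : \T^d \to \Om$ by letting the $k$'th block of $\pi(x)$ consist of the first $\ell_k$ binary digits of $z_k(x)$. These are the digits of $x_{i(k)}$ in the positions $s_k+1,\ldots,s_k+\ell_k$. The digits of $x_1,\ldots,x_d$ that are not used by $\pi$ are called \emph{free}.

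For a probability measure $\mu$ on $\Om$, we denote by $m_\mu$ the probability measure on $\T^d$ under which $\pi(x)$ has law $\mu$, while the free digits are independent fair bits, independent of $\pi(x)$. Every coordinate has infinitely many free digits, so that binary expansions are $m_\mu$-a.e.\ unique. Note that $m_\lambda$ is the Lebesgue measure.

\begin{proposition}\label{prop.transfer}
Let $(s_k)$ be admissible and let $\mu$ be a $\cT$-quasi-invariant probability measure.
\begin{enumerate}
\item The translation $R_\theta$ is minimal and $m_\mu$-nonsingular. For $m_\mu$-a.e.\ $x$, the pair $(\pi(x+\theta),\pi(x))$ belongs to $\cT$ and $\om_{m_\mu}(x+\theta,x) = \om_\mu(\pi(x+\theta),\pi(x))$.
\item Let $\ka : \cT \to L$ be a cocycle over $(\Om,\mu)$ with values in a locally compact second countable group. The cocycle $\pi^*\ka$ for $R_\theta$ generated by $x \mapsto \ka(\pi(x+\theta),\pi(x))$ has the same Mackey range as $\ka$.
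\item If $\mu$ is ergodic, $(R_\theta,m_\mu)$ is ergodic and has the same type and associated flow as $(\cT,\mu)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $m = m_\mu$. Let $\mathcal{D} < \T^d$ be the subgroup of points with dyadic rational coordinates. For $\gamma \in \mathcal{D}$, the translation $R_\gamma$ only changes finitely many digits. So it is $m$-nonsingular, and the logarithm of its Radon-Nikodym derivative at $x$ is $\om_\mu(\pi(x+\gamma),\pi(x))$.

For $k \geq 2$, the digits of $x_{i(k)}$ in the positions $s_{k-1}+\ell_{k-1}+1,\ldots,s_k$ are free. By \eqref{eq.admissible}, their number $g_k$ is at least $s_{k-1}+k$. We read them as an integer $j_k(x) \in [0,2^{g_k})$ and define
$$E_n = \{x \in \T^d \mid 2^{s_{k-1}} \leq j_k(x) < 2^{g_k} - 2^{s_{k-1}} \;\;\text{for all $k > n$}\} \; .$$
The sets $E_n$ increase and $m(E_n) \geq 1 - 2^{1-n}$. Let $q \in \Z$ with $|q| \leq 2^{s_n}$. On $E_n$, the translation by $q(\theta-\theta_n)$ replaces $j_k$ by $j_k+q$ for all $k > n$ and changes no other digit. Adding $q$ to each of these $j_k$ modulo $2^{g_k}$ preserves $m$. We have thus shown the following.
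\begin{equation}\label{eq.small}
\text{If $|q| \leq 2^{s_n}$, the restriction of $R_{q(\theta-\theta_n)}$ to $E_n$ preserves both $m$ and $\pi$.}
\end{equation}

1. Write $\pm\theta = \pm\theta_n \pm (\theta-\theta_n)$. Since $\theta_n \in \mathcal{D}$, it follows from \eqref{eq.small} that both $R_\theta$ and $R_{-\theta}$ map nonnegligible subsets of the conull set $\bigcup_n E_n$ to nonnegligible sets. So $R_\theta$ is nonsingular. The same decomposition gives the statements on $\pi$ and on the Radon-Nikodym cocycle.

Now take $\gamma = 2^{-j} e_i$. For $n > j$ with $i(n) = i$, put $q_n = 2^{s_n - j}$. Then $q_n \theta_n = \gamma$ in $\T^d$, so that
\begin{equation}\label{eq.approach}
q_n \theta = \gamma + \eta_n \quad\text{with}\quad \eta_n = q_n(\theta-\theta_n) \to 0 \; .
\end{equation}
So the closure of $\Z\theta$ contains $\mathcal{D}$, and $R_\theta$ is minimal.

2. Composition with $\pi \times \mathrm{id}$ is an $L$-equivariant embedding of $\cA(\ka)$ into $\cA(\pi^*\ka)$. We prove that it is onto. Let $P$ be the unit ball of $L^\infty(L)$, which is weak$^*$ compact and metrizable, and let $L$ act on $P$ by left translation. An element of the unit ball of $\cA(\pi^*\ka)$ is the same as a Borel map $\Phi : \T^d \to P$ such that
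\begin{equation}\label{eq.equivariant}
\Phi(x+\gamma) = \ka(\pi(x+\gamma),\pi(x)) \cdot \Phi(x) \quad\text{for $m$-a.e.\ $x$,}
\end{equation}
for all $\gamma \in \Z\theta$. We claim that \eqref{eq.equivariant} then holds for all $\gamma \in \mathcal{D}$.

By the cocycle identity, it suffices to consider $\gamma = 2^{-j} e_i$. Take $\eta_n$ as in \eqref{eq.approach}. Given $\eps > 0$, choose a compact set $K$ with $m(K) > 1-\eps$ on which $\Phi$ is continuous. By \eqref{eq.small}, the set of $x \in E_n$ with $x + \eta_n \notin K$ has measure less than $\eps$. Since $\eta_n \to 0$ and $m(E_n) \to 1$, it follows that $\Phi \circ R_{\eta_n} \to \Phi$ in measure. As $R_\gamma$ is nonsingular, also $\Phi \circ R_{\gamma+\eta_n} \to \Phi \circ R_\gamma$ in measure.

When $x + \gamma \in E_n$, we have $\pi(x+q_n\theta) = \pi(x+\gamma)$ by \eqref{eq.small}. For a.e.\ such $x$, formula \eqref{eq.equivariant} applied to $q_n\theta$ therefore reads
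$$\Phi(x+\gamma+\eta_n) = \ka(\pi(x+\gamma),\pi(x)) \cdot \Phi(x) \; .$$
Letting $n \to \infty$ proves the claim.

Any change of finitely many digits of $x$ is given by adding an element of $\mathcal{D}$. By the claim, $\Phi$ is essentially invariant under changing finitely many free digits. Kolmogorov's zero-one law implies that $\Phi = \Phi_0 \circ \pi$ a.e. Using the claim once more, we get that $\Phi_0(a) = \ka(a,a') \cdot \Phi_0(a')$ for a.e.\ $(a,a') \in \cT$. So $\Phi_0$ defines an element of $\cA(\ka)$.

3. By points 1 and 2, the associated flows coincide, and ergodicity follows. If $\rho \cdot \mu$ is a $\cT$-invariant measure equivalent with $\mu$, then $(\rho \circ \pi) \cdot m$ is $R_\theta$-invariant and has the same total mass. So the types coincide as well.
\end{proof}

\section{Real analytic skew products}\label{sec.analytic}

\begin{theorem}\label{thm.cocycle}
Let $\ka : \cT \to \Lambda$ be a cocycle over $(\Om,\lambda)$. There exist a minimal translation $R_\theta$ of $\T^2$ and a real analytic map $A : \T^2 \to G$ such that the cocycle generated by $A$ over $(\T^2,\Leb)$ has the same Mackey range as the $G$-valued cocycle $\ka$.
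\end{theorem}
\begin{proof}
By Lemma \ref{lem.blocks}, we may assume that $\ka$ is given by \eqref{eq.nearest}. We identify $G$ with $\R^2$, with product $(c,b)(c',b') = (c+c',b+e^c b')$. The product and the inverse extend to entire maps. Fix a complete right invariant metric on $G$.

By reading the first $\ell_k$, resp.\ $\ell_{k+1}$, binary digits of the two variables, we view $u_k$ as a step function $\T^2 \to G$. The map $U_{k-1}$ takes finitely many values, where $U_0 = e$. Trigonometric polynomials are dense for convergence in measure. We can thus choose $\wt{u}_k : \T^2 \to G$, whose two coordinates are real trigonometric polynomials, such that outside a subset of $\T^2$ of measure $2^{-k}$,
\begin{equation}\label{eq.trig}
\dist\bigl(g \, u_k \, \wt{u}_k^{\,-1} g^{-1},e\bigr) \leq 2^{-k} \quad\text{for every value $g$ of $U_{k-1}$.}
\end{equation}

We use the notation of Section \ref{sec.transfer} with $d=2$ and construct an admissible sequence by induction, starting from any $s_1,s_2$ that satisfy \eqref{eq.admissible}. Once $s_1,\ldots,s_{n+1}$ are chosen, define
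$$\wt{U}_n(x) = \wt{u}_1(z_1(x),z_2(x)) \cdots \wt{u}_n(z_n(x),z_{n+1}(x)) \quad\text{and}\quad A_n(x,t) = \wt{U}_n(x+t) \, \wt{U}_n(x)^{-1} \; .$$
Then $A_n$ extends to an entire map $\C^2 \times \C^2 \to \C^2$ that is $\Z^2$-periodic in $x$. Choose $s_{n+2}$ so large that \eqref{eq.admissible} holds and
\begin{equation}\label{eq.choice}
\|A_n(x,t) - A_n(x,\theta_{n+1})\| \leq 2^{-n} \quad\text{whenever $\|\operatorname{Im} x\| \leq n$ and $\|t - \theta_{n+1}\| \leq 2^{1-s_{n+2}}$.}
\end{equation}
This estimate applies to $t = \theta_{n+2}$ and to $t = \theta$.

By \eqref{eq.key}, the last factor of $\wt{U}_{n+1}$ is invariant under $R_{\theta_{n+2}}$. Hence, $A_{n+1}(x,\theta_{n+2}) = A_n(x,\theta_{n+2})$. By \eqref{eq.choice}, the maps $A_n(\cdot,\theta_{n+1})$ therefore converge locally uniformly on $\C^2$. The limit is entire and restricts to a real analytic map $A : \T^2 \to G$. Again by \eqref{eq.choice}, we have $A(x) = \lim_n A_n(x,\theta)$.

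Put $\psi_n(x) = U_n(\pi(x)) \, \wt{U}_n(x)^{-1}$. Omitting the arguments,
$$\psi_n = \bigl(U_{n-1} \, u_n \, \wt{u}_n^{\,-1} \, U_{n-1}^{-1}\bigr) \, \psi_{n-1} \; .$$
The map $(z_n,z_{n+1}) : \T^2 \to \T^2$ preserves the Lebesgue measure. So by \eqref{eq.trig}, we have $\dist(\psi_n,\psi_{n-1}) \leq 2^{-n}$ outside a set of measure $2^{-n}$. It follows that $\psi_n$ converges a.e.\ to a Borel map $\psi : \T^2 \to G$. Taking the limit in
$$A_n(x,\theta) = \psi_n(x+\theta)^{-1} \, U_n(\pi(x+\theta)) \, U_n(\pi(x))^{-1} \, \psi_n(x) \; ,$$
we find that $A(x) = \psi(x+\theta)^{-1} \, \ka(\pi(x+\theta),\pi(x)) \, \psi(x)$ for a.e.\ $x$. So the cocycle generated by $A$ is cohomologous with $\pi^*\ka$. The theorem now follows from Proposition \ref{prop.transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.analytic}]
By Proposition \ref{prop.measurable} and Theorem \ref{thm.cocycle}, we find a minimal translation $R_\theta$ and a real analytic map $A = (c,b) : \T^2 \to G$ that generates a cocycle with Mackey range $\al \circ \chi$. The action $G \actson \R$ extends to an analytic action on $\RP^1$, in which $\R$ is conull. Points 1 and 2 thus follow from Lemma \ref{lem.affine}.

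To prove point 3, note that $\Delta$ commutes with $\Gamma$ and generates a free, proper, cocompact action of $\Z$, with fundamental domain $1 \leq \|w\| < 2$. Up to a null set, the orbit relation of $\Gamma \actson M$ is the restriction to this domain of the orbit relation of $\Gamma \times \Z \actson \R^n \times \R^n \times \T^2$. The latter action is essentially free, because $R_\theta$ is free and $\Gamma \actson \R^n$ is essentially free.

Since $n \geq 3$, the group $\SL(n,\R)$ acts transitively on the linearly independent pairs $(v,w)$, with noncompact stabilizer. So $\Gamma \actson \R^n \times \R^n$ is ergodic. This is immediate for dense subgroups, and it is Moore's theorem \cite[Theorem 2.2.6]{Zim84} for lattices. The action of $\Gamma$ preserves the Lebesgue measure, while the Jacobian of $\Delta$ equals $e^{c(x)}$. The invariant functions of the Maharam extension are therefore exactly the functions of $(x,s) \in \T^2 \times \R$ that are invariant under $(x,s) \mapsto (x+\theta,s+c(x))$. By point 1, the associated flow is $\al$.
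\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}.1]
We apply Theorem \ref{thm.krieger}. If $S$ has type II$_1$, we take a minimal translation of $\T^3$. Otherwise, we take the diffeomorphism \eqref{eq.skew} of $\T^2 \times \RP^1 \cong \T^3$, where $\al$ is the associated flow of $S$. In type III, there is nothing left to prove. If $S$ has type II$_\infty$, then $\al$ is the translation flow, so that $c = \vphi \circ R_\theta - \vphi$ a.e.\ for a Borel function $\vphi$. The infinite measure $e^{-\vphi(x)} \, dx \, dy$ on $\T^2 \times \R$ is then invariant under \eqref{eq.skew}, which thus has type II$_\infty$.
\end{proof}

\section{Smooth diffeomorphisms that are conjugate to a translation}\label{sec.torus}

We now dispense with the fiber $\RP^1$, by letting the coordinates of the torus take turns in playing its role.

\begin{theorem}\label{thm.torus}
Let $d \geq 2$ and let $\mu$ be a Markov measure as in Lemma \ref{lem.blocks}.2. There exist an admissible sequence and a homeomorphism $H$ of $\T^d$ such that $H_* m_\mu$ is equivalent with the Lebesgue measure and $f = H \circ R_\theta \circ H^{-1}$ is a $C^\infty$ diffeomorphism that is smoothly isotopic to the identity.
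\end{theorem}
\begin{proof}
\emph{Smooth transition densities.} For $z,w \in \T$, let $a$ consist of the first $\ell_k$ digits of $z$ and $a'$ of the first $\ell_{k+1}$ digits of $w$. Put $p_k(z,w) = 2^{\ell_{k+1}} \mu(a_{k+1} = a' \mid a_k = a)$. Then $p_k$ is a strictly positive step function and $\int_\T p_k(z,w) \, dw = 1$ for all $z$.

Write $M_k = \prod_{j < k} \max p_j$ and choose integers $r_k \geq \ell_k + k + 1 + \log_2 M_k$. Let $C_k \subset \T$ be the union of the half-open dyadic intervals of length $2^{-r_k}$ whose closure does not meet $2^{-\ell_k}\Z$. Then
\begin{equation}\label{eq.bad}
\Leb(\T \setminus C_k) \leq 2^{-k} M_k^{-1} \; .
\end{equation}
Let $\wt{p}_k$ be the convolution of $p_k$ with a smooth probability density supported in the open rectangle $|z| < 2^{-r_k}$, $|w| < 2^{-r_{k+1}}$. Then $\wt{p}_k$ is smooth and
\begin{equation}\label{eq.smoothed}
\min p_k \leq \wt{p}_k \leq \max p_k \; , \qquad \int_\T \wt{p}_k(z,w) \, dw = 1 \; , \qquad \wt{p}_k = p_k \;\;\text{on $C_k \times C_{k+1}$.}
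\end{equation}

\emph{Construction of $H$ and $f$.} We choose an admissible sequence that also satisfies $s_{k+1} \geq s_k + r_k$ for all $k$. Once $s_k$ and $s_{k+1}$ are known, define $h_k : \T^d \to \T^d$ as the map that only changes the coordinate $i = i(k+1)$, by
$$x_i \mapsto 2^{-s_{k+1}} \int_0^{2^{s_{k+1}} x_i} \wt{p}_k(z_k(x),w) \, dw \; .$$
Note that $z_k(x)$ does not depend on $x_i$. By \eqref{eq.smoothed}, $h_k$ is a $C^\infty$ diffeomorphism with Jacobian $\wt{p}_k(z_k(x),z_{k+1}(x))$. It maps every half-open dyadic cube of side at least $2^{-s_{k+1}}$ onto itself. It commutes with all translations $R_\gamma$ satisfying $z_k(\gamma) = z_{k+1}(\gamma) = 0$. By \eqref{eq.key}, it commutes with $R_{\theta_{k+1}}$.

Put $H_n = h_1 \circ \cdots \circ h_n$ and $f_n = H_n \circ R_{\theta_{n+1}} \circ H_n^{-1}$. Both only depend on $s_1,\ldots,s_{n+1}$. Since $h_{n+1}$ commutes with $R_{\theta_{n+2}}$, we have
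$$f_{n+1} = H_n \circ R_{\theta_{n+2}} \circ H_n^{-1} \; .$$
Also, $h_{n+1}$ moves points by at most $2^{-s_{n+2}}$. Fix a complete metric on the Polish group $\Diff^\infty(\T^d)$. We can choose $s_{n+2}$ so large that $\dist(f_{n+1},f_n) \leq 2^{-n}$ and that the uniform distance between $H_{n+1}$ and $H_n$ is at most $2^{-n}$. Then $f_n$ converges to a diffeomorphism $f$ and $H_n$ converges uniformly to a continuous map $H$, with $f \circ H = H \circ R_\theta$. All $f_n$ belong to the closed subgroup of diffeomorphisms that are smoothly isotopic to the identity. The same then holds for $f$.

We call \emph{$n$-cube} a half-open dyadic cube of side $2^{-s_{n+2}}$. The maps $h_k$ with $k > n$ preserve every $n$-cube $Q$, so that $H(\overline{Q}) = H_n(\overline{Q})$. In particular, $H$ is surjective. If $H(x) = H(x')$, the $n$-cubes containing $x$ and $x'$ have intersecting closures for all $n$, so that $x = x'$. Thus, $H$ is a homeomorphism. It follows that $H(\partial Q) = H_n(\partial Q)$, which is a Lebesgue null set.

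\emph{Comparison of the measures.} Write $m = m_\mu$ and $\wt{m}(E) = \Leb(H(E))$. It remains to prove that $m \sim \wt{m}$. Denote by $J_n$ the Jacobian of $H_n$, so that
$$J_n = \prod_{k=1}^n \wt{p}_k(z_k,z_{k+1}) \circ h_{k+1} \circ \cdots \circ h_n \; , \qquad\text{and put}\quad P_n = \prod_{k=1}^n p_k(z_k,z_{k+1}) \; .$$
An $n$-cube is given by prescribing the blocks $a_1,\ldots,a_{n+1}$ and finitely many free digits. So for every union $E$ of $n$-cubes,
\begin{equation}\label{eq.densities}
m(E) = \int_E P_n(x) \, dx \quad\text{and}\quad \wt{m}(E) = \int_E J_n(x) \, dx \; .
\end{equation}
Put $D_k = z_k^{-1}(C_k)$. Since $s_k + r_k \leq s_{k+1}$, the sets $D_1,\ldots,D_{n+1}$ are unions of $n$-cubes. Both $P_n$ and $J_n$ are bounded by $M_{n+1}$. By \eqref{eq.bad} and \eqref{eq.densities}, the complement of $D_{n+1}$ has measure at most $2^{-n-1}$ for both $m$ and $\wt{m}$. So the increasing union of the sets $W_K = \bigcap_{k \geq K} D_k$ is conull for both measures.

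The map $h_{k+1} \circ \cdots \circ h_n$ preserves all $k$-cubes. It thus preserves the set $D_k \cap D_{k+1}$ and the function $p_k(z_k,z_{k+1})$. By \eqref{eq.smoothed}, the $k$'th factors of $J_n$ and $P_n$ are equal on $D_k \cap D_{k+1}$. Writing $L_K = \prod_{k < K} (\max p_k / \min p_k)$, we conclude that
$$L_K^{-1} P_n \leq J_n \leq L_K P_n \quad\text{on $D_K \cap \cdots \cap D_{n+1}$.}$$
Let $E$ be a finite union of half-open dyadic cubes. We apply \eqref{eq.densities} to $E \cap D_K \cap \cdots \cap D_{n+1}$ and let $n \to \infty$. This gives
$$L_K^{-1} \, m(E \cap W_K) \leq \wt{m}(E \cap W_K) \leq L_K \, m(E \cap W_K) \; .$$
By the monotone class theorem, the same holds for all Borel sets $E$. So $m$ and $\wt{m}$ are equivalent on every $W_K$, and hence on $\T^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}.2]
As explained in Section \ref{sec.prelim}, we can take an ergodic measure $\mu$ such that $(\cT,\mu)$ has the same type and associated flow as $S$. By Lemma \ref{lem.blocks}, we may assume that Theorem \ref{thm.torus} applies to $\mu$. Then $H$ is a nonsingular isomorphism between $(R_\theta,m_\mu)$ and $(f,\Leb)$. By Proposition \ref{prop.transfer} and Theorem \ref{thm.krieger}, $f$ is orbit equivalent to $S$.
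\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.factors}]
By \cite{Con76,Haa87}, every injective factor of type II or III with separable predual is the crossed product of an ergodic nonsingular transformation of a nonatomic space. This crossed product only depends on the orbit equivalence class. So the first statement follows from Theorem \ref{thm.main}.2.

The diffeomorphism $f$ given by Theorem \ref{thm.torus} is isotopic to the identity, so that its mapping torus is diffeomorphic with $\T^3$. The suspension foliation has von Neumann algebra $(L^\infty(\T^2) \rtimes_f \Z) \mathbin{\overline{\otimes}} B(\ell^2(\N))$. The map $H$ induces a homeomorphism between this foliation and the suspension of $R_\theta$, which is linear.
\end{proof}

\section{Arbitrary manifolds of dimension at least three}\label{sec.manifolds}

We move a suspension flow to another manifold by slowing it down near a set that almost no orbit meets, and then take a time $t$ map. This technique goes back to Anosov \cite{Ano74}, and \cite{Haw83} contains earlier results of this kind in type III. We have to check that both steps preserve the entire associated flow.

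We call a nonsingular flow $(\psi_t)$ \emph{conservative} if for every Borel function $h \geq 0$, the integral $\int_\R h(\psi_t(x)) \, dt$ equals $0$ or $+\infty$ for a.e.\ $x$. The following two lemmas are variants of well known facts. In the first one, we do not assume ergodicity.

\begin{lemma}\label{lem.time-t}
Let $(\psi_t)$ be a conservative nonsingular flow on $(X,\mu)$. For a.e.\ $t > 0$, every $\psi_t$-invariant function in $L^\infty(X)$ is invariant under the whole flow.
\end{lemma}
\begin{proof}
Let $\mathcal{E}$ be the set of $\xi \in \R$ for which the unit ball of $L^\infty(X)$ contains a nonzero $F$ with $F \circ \psi_t = e^{i\xi t} F$ for all $t$. This set is analytic. Assume that it is not a null set. By the Jankov-von Neumann theorem, we find a Borel set $E \subset \mathcal{E}$ of finite positive measure and a jointly measurable choice $(F_\xi)_{\xi \in E}$ of such eigenfunctions. Put $g(x) = \int_E F_\xi(x) \, d\xi$. By the theorems of Fubini and Plancherel,
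$$\int_\R |g(\psi_t(x))|^2 \, dt = 2\pi \int_E |F_\xi(x)|^2 \, d\xi \quad\text{for a.e.\ $x$.}$$
The right hand side is finite, and it is nonzero on a nonnegligible set. This contradicts conservativity.

So for a.e.\ $t > 0$, none of the numbers $2\pi k/t$ with $k \in \Z \setminus \{0\}$ belongs to $\mathcal{E}$. Take such a $t$ and a $\psi_t$-invariant $F \in L^\infty(X)$. The $k$'th Fourier coefficient of the periodic map $r \mapsto F \circ \psi_r$ is an eigenfunction for $2\pi k/t$, and thus vanishes for $k \neq 0$. So this map is constant.
\end{proof}

\begin{lemma}\label{lem.embed}
Let $N$ be a closed connected manifold of dimension $d \geq 3$. Let $U \subset \T^d$ be the set of points with at most one coordinate equal to $0$. Then $U$ is diffeomorphic with a conull open subset of $N$.
\end{lemma}
\begin{proof}
Consider the Morse function $\Psi(x) = \sum_j \cos^2(\pi x_j)$ on $\T^d$, whose value at each critical point equals the index. Put $K = \{\Psi \leq 3/2\}$. A point belongs to $U$ if and only if its descending gradient trajectory meets $K$. So $U$ is obtained from $K$ by attaching the collar $\partial K \times [0,+\infty)$, and $U$ is diffeomorphic with the interior of $K$.

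The manifold $K$ is orientable and consists of a ball with $d$ handles of index one. In dimension at least three, this determines $K$ up to diffeomorphism, see \cite[Section VI.11]{Kos93}. The product of a disc with $d$ holes and a $(d-2)$-ball has the same description. So $U$ is diffeomorphic with $(\R^2 \setminus \{d \text{ points}\}) \times \R^{d-2}$, which is open and conull in $\R^d$. Finally, for any Riemannian metric on $N$, the complement of the cut locus of a point is open, conull and diffeomorphic with $\R^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}.3]
Write $d = \dim N$. By \cite{BFK81}, $N$ carries an ergodic $C^\infty$ diffeomorphism that preserves a smooth volume. We may thus assume that $S$ is not of type II$_1$.

By Section \ref{sec.torus}, $S$ is orbit equivalent to a diffeomorphism $f$ of $\T^{d-1}$ that is isotopic to the identity. We identify its mapping torus with $\T^d$. Let $(\vphi_t)$ be the suspension flow, generated by the vector field $V$. Its Maharam extension $(\wt{\vphi}_t)$ on $\T^d \times \R$ is generated by $\wt{V} = V + (\dv V) \, \partial_s$ and is isomorphic with the suspension of the Maharam extension of $f$. So the algebra of $\wt{\vphi}$-invariant functions, with the translation action in the variable $s$, is the associated flow of $f$. Since $f$ is ergodic on a nonatomic space, it is conservative. By \cite{Mah64}, so is its Maharam extension. Therefore, the flow $\wt{\vphi}$ is conservative.

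Using Lemma \ref{lem.embed}, we also view $U \subset \T^d$ as a conull open subset of $N$. Choose smooth functions $\beta_k \geq 0$ with compact support in $U$ and without common zero in $U$. Put $\rho = \sum_k \eps_k \beta_k$, where $\eps_k > 0$ is so small that $\eps_k\beta_k$ and $\eps_k \beta_k V$ have $C^k$-norm at most $2^{-k}$ on $N$. Then $\rho$ is bounded and strictly positive on $U$, and $\rho V$ extends by zero to a $C^\infty$ vector field on $N$. Let $(\psi_t)$ be its flow.

The set $\T^d \setminus U$ is a finite union of subtori of codimension two, so that its $\vphi$-saturation is a null set. On the complement $U_0 \subset U$ of this saturation, $\psi$ is a time change of $\vphi$ and has the same orbits. With respect to the volume of $\T^d$, the Maharam extension $\wt{\psi}$ is generated on $U \times \R$ by
$$\rho V + (\rho \dv V + V\rho) \, \partial_s \; .$$
This vector field is the image of $\rho \wt{V}$ under the map $(x,s) \mapsto (x,s+\log \rho(x))$, which commutes with the translations in $s$. After this change of variables, $\wt{\psi}$ is thus a time change of $\wt{\vphi}$ on $U_0 \times \R$. By substituting the time variable in the defining integral, we see that $\wt{\psi}$ is conservative. An essentially invariant function for a flow is a.e.\ equal to a strictly invariant one, see \cite[Proposition B.5]{Zim84}. So $\wt{\psi}$ and $\wt{\vphi}$ have the same invariant functions.

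By Lemma \ref{lem.time-t}, we can fix $t > 0$ such that these are also the invariant functions of the single transformation $\wt{\psi}_t$. Then the diffeomorphism $\psi_t$ of $N$ has the same associated flow as $f$, and is in particular ergodic. If $f$ has type II$_\infty$, the flow $\vphi$ preserves an infinite $\sigma$-finite measure $\nu \sim \Leb$. Then $\psi$ preserves $\rho^{-1} \cdot \nu$, which is infinite because $\rho$ is bounded. So in all cases, $\psi_t$ and $f$ have the same type. By Theorem \ref{thm.krieger}, $\psi_t$ is orbit equivalent to $S$.

The last sentence of Theorem \ref{thm.main} follows by applying points 1, 2 and 3 to the transformations given by Theorem \ref{thm.analytic}.2.
\end{proof}

\end{document}
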